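\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\np{\noindent}
\def\endpf{\hfill$\Box$\bigskip}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cC{{\cal C}}
\def\cF{{\cal F}}
\def\cL{{\cal L}}
\def\cT{{\cal T}}
\def\Sk{{\rm Sk}}

\begin{document}
\title{Markov's theorem for families of links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Markov's theorem and its transverse analogue describe the path components of a space of links in terms of closed braids. We study the whole homotopy type. Our main result is that, for every open book on a closed 3-manifold, the space of closed braids and positive Markov moves is weakly homotopy equivalent to the space of links transverse to the supported contact structure. We also identify the space of closed braids and Markov moves of both signs in $\R^3$. It satisfies a full $h$-principle, but it is not equivalent to the space of smooth links by inclusion: each component contains a 2-sphere on which the positive and negative moves are linked.
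\end{abstract}

\section{Introduction:}

Let $M$ be a closed connected oriented 3-manifold with an open book decomposition, with binding $B$ and fibration $\theta:M-B\to S^1$. Near each component of $B$ fix coordinates $(\zeta,z)$, where $\zeta=re^{i\theta}$ and $z$ runs along $B=\{\zeta=0\}$. We also allow the classical case $M=\R^3=\C\times\R$, with $B$ the $z$ axis. Fix a nonempty finite union $S$ of circles $\R/2\pi\Z$. A {\em link} is a smooth embedding $\gamma:S\to M$, and $\cL$ is the space of links with the $C^\infty$ topology.

A {\em closed braid} is a link which misses $B$ and has $\theta'>0$. A Markov move is not a path of closed braids, since it changes the number of strands. To obtain a space which contains the moves we let the links touch the binding, subject to the following conditions.
\begin{enumerate}
\item[(1)] Off the binding nothing is changed:
\begin{itemize}\item If $\gamma(t)\notin B$, then $\theta'(t)>0$.\end{itemize}
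\item[(2)] On the binding the link travels in a definite direction:
\begin{itemize}\item If $\gamma(t)\in B$, then $z'(t)\neq0$.\end{itemize}
\item[(3)] To exclude negative moves we prescribe that direction:
\begin{itemize}\item If $\gamma(t)\in B$, then $z'(t)>0$.\end{itemize}
\end{enumerate}
Let $\cB\subset\cL$ be the space of {\em braided links}, defined by (1) and (2), and let $\cB_+$ be the subspace defined by (1) and (3).

The basic example, taken from \cite{OS}, is the family of arcs
$$\zeta=(\tau-3t^2)+i(\tau t-t^3),\qquad z=\pm t .$$
Here $r^2\theta'=\tau^2+3t^4$, so these arcs are braided, and a Markov move of sign $\pm$ takes place as $\tau$ passes through $0$. In general the components of $\cB$ are the classes of closed braids under braid isotopy and Markov moves, and those of $\cB_+$ are the classes under braid isotopy and positive moves (Proposition 1 below).

The theorems of Alexander and Markov \cite{Bir} therefore say that in $\R^3$ the inclusion $\cB\subset\cL$ is a bijection on components. Birman and Wrinkle \cite{BW} combined this fact with the work of Garside to prove that isotopic holonomic knots are holonomically isotopic, and they contrasted their result with the rigidity of knots in contact geometry. On the contact side closed braids describe the {\em transverse} links, those which cross the contact planes positively. Let $\xi$ be a contact structure supported by the open book (on $\R^3$, $\xi=\ker(dz+r^2d\theta)$), and let $\cT$ be its space of transverse links.

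\medskip
\np{\bf Theorem \cite{Ben,OS,Wr,Pav}:} {\it Transverse isotopy classes of transverse links correspond bijectively to closed braids up to braid isotopy and positive Markov moves.}
\medskip

\np In $\R^3$ the existence of a braid representative is due to Bennequin, and its uniqueness to Orevkov--Shevchishin and Wrinkle. Pavelescu treated general open books. These are statements about $\pi_0$. The higher homotopy groups of spaces of knots in contact manifolds have since become a subject in their own right (see \cite{FMP,MA} for Legendrian knots), but to our knowledge no transverse Markov theorem was available even for $\pi_1$. We prove one in all degrees.

\begin{theorem}
For every open book, and in $\R^3$, the spaces $\cB_+$ and $\cT$ are weakly homotopy equivalent. More precisely, when $\xi$ is in the normal form of \S2, both inclusions
$$\cB_+\;\longleftarrow\;\cB_+\cap\cT\;\longrightarrow\;\cT$$
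are weak homotopy equivalences.
\end{theorem}

\np The definition of $\cB_+$ does not mention a contact structure. Thus the weak homotopy type of $\cT$ can be read from any supporting open book, and that of $\cB_+$ is the same for all open books which support $\xi$.

With moves of both signs the answer is different. Let $M=\R^3$. For a link $\gamma=(\zeta,z)$ and a smooth function $u:S\to\R$, put
$$W_u=(i\zeta,u)=\partial_\theta+u\,\partial_z .$$
A {\em formal braid} is a triple $(\gamma,u,v)$, where $v_s$, $0\le s\le1$, is a path in $C^\infty(S,\R^3-0)$ from $\gamma'$ to $W_u$. In particular $u\neq0$ wherever $\gamma$ meets the axis. No differential inequality is imposed on $\gamma$. Let $\cF$ be the space of formal braids. A braided link determines one, with $u=z'$ and $v$ the linear path.

\begin{theorem}
In $\R^3$ the map $\cB\to\cF$ is a weak homotopy equivalence.
\end{theorem}

\begin{theorem}
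In $\R^3$ the kernel of $\pi_2(\cB)\to\pi_2(\cL)$ contains an element of infinite order, for every base point in $\cB$.
\end{theorem}

In \S2 we collect the tools and prove Theorem 0, which braids a whole family of arcs at once. Theorems 1 and 2 are deduced in \S3. In \S4 we prove Theorem 3 and return to holonomic knots.

\medskip
\np{\bf Remark:} The proofs in \cite{Ben,OS,Pav} push each backward arc across the binding, after dealing with the finitely many ways in which other arcs can obstruct it in a generic 0- or 1-parameter family. With arbitrarily many parameters there is no such finite list. Instead we rotate the offending arcs steadily forward, and cancel the accumulated angle on the binding at finitely many heights. We never need to know the singularities of the family.

\section{Background and notation:}

A {\em family} is a continuous map $p\mapsto\gamma_p$ from a disc $P=D^k$, $k\geq0$, to $\cL$. Functions on $P\times S$ are continuous families of smooth functions of $t\in S$, and a prime means $\partial/\partial t$. To prove that an inclusion $X\subset Y$ is a weak equivalence, it suffices to deform into $X$ every map $(P,\partial P)\to(Y,X)$, keeping $\partial P$ in $X$. We use two elementary facts repeatedly.

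\begin{enumerate}
\item[(E1).] Suppose that $P\times S$ is covered by finitely many open sets, on each of which $dh(\gamma')>0$ for some function $h$ on $M$. Then a family of curves which satisfies the same inequalities and is sufficiently $C^0$-close to $\gamma$ consists of embeddings. Indeed, nearby values of $t$ are separated by some $h$, and distant ones by closeness to $\gamma$.

\item[(E2).] Let $h$ be one coordinate of a coordinate patch, and $D$ a compact subset of the patch. By an arbitrarily $C^\infty$-small change of this coordinate alone, we may assume that each $h\circ\gamma_p$ has finitely many critical points, and takes each value finitely often, on $\gamma_p^{-1}(D)$. To do so, cut off $h$, replace $h\circ\gamma_p$ by a Fej\'er mean of large degree $N-1$ plus $\varepsilon\sin Nt$, and splice in this nonconstant trigonometric polynomial near $\gamma_p^{-1}(D)$.
\end{enumerate}

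\np{\bf The contributions of Bennequin.} We need two ideas from \cite{Ben}, also central in \cite{OS}. The first is given here in a form suited to families.

\begin{enumerate}
\item[(B1).] {\em Wrinkling.} Let $R$ be a complete vector field, and let $Z\subset P\times S$ be compact with finite fibers over $P$. Assume that on $Z$ we have $R\ne0$, and that $\gamma'$ is not a negative multiple of $R$ there. Fix $C>0$. Take $\chi:P\times S\to[0,1]$ equal to $1$ on $Z$ and supported near $Z$, let $\bar\chi$ be its mean over each circle, and put $\ell=C\int_0^t(\chi-\bar\chi)$. By Dini's theorem the lengths of the fibers of the closed $\varepsilon$-neighborhood of $Z$ tend to $0$ uniformly. So $\bar\chi$ and $\ell$ can be made as small as we like. Move $\gamma_p(t)$ along $R$ for time $s\ell(p,t)$, $0\le s\le1$. The resulting curves are $C^0$-close to $\gamma$, and their velocity is uniformly close to
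$$\gamma'+sC\chi R .$$
Near each point of $Z$ some function increases along both $\gamma'$ and $R$, so these curves are links, by (E1).

\item[(B2).] {\em Slopes.} On an arc transverse to $\ker(dz+r^2d\theta)$ and off the axis, $d\theta/dz>-1/r^2$ where $z'>0$, and $d\theta/dz<-1/r^2$ where $z'<0$. This is immediate from $z'+r^2\theta'>0$.
\end{enumerate}

\np{\bf The contributions of Gay and Licata.} Let $M$ be closed. By the construction in \cite[\S4]{GL}, after an isotopy of $\xi$ and for a suitable choice of the coordinates near $B$, there are a contact form $\alpha$ for $\xi$ on $M-B$, a vector field $V$ on $M$ and a smooth function $F:M\to(-\infty,0]$ such that:
\begin{enumerate}
\item[(G1).] $F^{-1}(0)=B$. Near $B$ we have $\alpha=r^{-2}dz+d\theta$, $V=-\frac r2\partial_r$ and $F=-r^2$.
\item[(G2).] $V$ is tangent to the pages. On each page $d\alpha$ is a positive area form and $\iota_Vd\alpha=\alpha$.
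\item[(G3).] On each open page $F$ is Morse, with critical points of index $0$ and $1$, and $V$ is gradient-like for it. Thus the zeros of $V$ in a page are hyperbolic sources and saddles, and $dF(V)>0$ elsewhere.
\end{enumerate}
This is the normal form meant in Theorem 1. By Gray's theorem the isotopy does not change the homeomorphism type of $\cT$. In $\R^3$ we simply put $\alpha=r^{-2}dz+d\theta$.

Let $\phi^t$ be the flow of $V$, and $\Gamma$ the set of its zeros in $M-B$. The {\em skeleton} $\Sk$ is the set of points whose forward orbits converge to $\Gamma$. All other orbits converge to $B$. The function $f=\sup_t F\circ\phi^t$ is lower semicontinuous, so its sublevel sets are compact; $\Sk$ is one of them.

Call a subset of $\C\times\R$ {\em star-shaped} if together with $(\zeta,z)$ it contains $(\kappa\zeta,z)$ for all $0\le\kappa\le1$. A {\em chart} is an open set $\Omega\subset M$, identified with an open star-shaped set so that $B=\{\zeta=0\}$, $\theta=\arg\zeta$ and $\xi=\ker(dz+r^2d\theta)$. We need three consequences of (G1)--(G3), of which the first is essentially \cite[Theorem 1.1]{GL}.

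\begin{enumerate}
\item[(G4).] {\em The coordinates $(\zeta,z)$ extend to $M-\Sk$, and restricting $z$ to a proper open arc of a component of $B$ gives a chart.} Extend $z$ to be constant along orbits. The form $\alpha$ annihilates $V$ but not the pages, so $\xi=\ker(dz+\rho\,d\theta)$ for a function $\rho$. The contact condition says that $d\rho(V)\neq0$. Hence $\rho$ decreases strictly to $0$ along each orbit, and we put $r=\sqrt\rho$.

\item[(G5).] {\em There is $\delta>0$ such that, for any $c$, each compact subset $Y$ of $\{c<f\le c+\delta\}\cap(\Sk-\Gamma)$ lies in a smooth embedded surface $\Sigma\subset\Sk$ transverse to the pages.} The local stable manifolds of the saddles form such a surface $\Sigma_0$. Choose an open neighborhood $U$ of $\Gamma$ such that a forward orbit which stays in $U$ lies in $\Sigma_0\cup\Gamma$. Choose $\delta$ less than the minimum of $F\circ\phi^1-F$ on $\Sk-U$. By compactness $F>c$ on $\phi^T(Y)$ for some $T$. After time $T$ the function $F$ gains less than $\delta$, so these orbits stay in $U$. Take $\Sigma=\phi^{-T}(\Sigma_0)$.

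\item[(G6).] {\em Along $\Gamma$ the form $\alpha$ is a positive multiple of $d\theta$. If $R$ is tangent to one of the surfaces $\Sigma$ and $d\theta(R)=1$, then $\alpha(R)>0$.} By (G2), $L_V\alpha=\iota_Vd\alpha=\alpha-b\,d\theta$ for some function $b$. Wedging with $d\alpha$ gives $\alpha\wedge d\alpha=b\,d\theta\wedge d\alpha$, so $b>0$. This proves the first claim. For the second, $h(t)=\alpha(D\phi^tR)$ satisfies $\dot h=h-b$, so $h(0)\le0$ would force $h\to-\infty$. But $D\phi^tR$ is bounded as $t\to\infty$, because the flow on $\Sigma_0$ preserves $\theta$ and contracts the arcs $\theta={\rm const}$ exponentially.
\end{enumerate}

We can now state the result on which everything else rests. A point $(p,t)$ is {\em good} if $\gamma_p(t)\in B$ or $\theta'(p,t)>0$. A link is {\em admissible} in a chart if at each of its points in the chart $z'\ne0$ or $r^2\theta'>0$. Transverse links and braided links are admissible.

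\medskip
\np{\bf Theorem 0:} {\it Let $\gamma$ be a family of links which are admissible in a chart $\Omega$. Let $A\subset P\times S$ be a compact set on which $\gamma\in\Omega$ and $z'>0$. Then $\gamma$ can be deformed through admissible families in such a way that:
\begin{enumerate}
\item Only points in a compact subset of $\Omega$ move. They stay in $\Omega$, and $z$ changes by an arbitrarily $C^1$-small amount.
\item Good points stay good throughout, and at the end all points of $A$ are good.
\item If all the links are transverse, they remain transverse.
\end{enumerate}}

\np{\bf Proof of Theorem 0:} By the {\em transverse case} we mean the situation of part 3.

\smallskip
{\em Step 1: Preparation.} Choose a compact star-shaped set $D\subset\Omega$ whose interior contains the horizontal segments from $\gamma(A)$ to the axis, and a compact star-shaped neighborhood $D'\subset\Omega$ of $D$. Apply (E2) to $z$ on $D'$. This does not affect $\zeta$, and so does not affect goodness. From now on $z$ is never changed, and $\zeta$ is changed only where $z'\ne0$. The curves will therefore remain admissible immersions, and to see that they are embedded it is enough to compare points of equal height.

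For small $\varepsilon$, the points of $\gamma_p$ in $D'\cap\{r\le2\varepsilon\}$ have $z'\neq0$ and have distinct heights. Otherwise compactness and Rolle's theorem would give a double point, or a zero of $z'$, on the axis. Let $\chi:\Omega\to[0,1]$ be supported in $D'\cap\{r\le2\varepsilon\}$ and equal to $1$ on $D\cap\{r\le\varepsilon\}$. Deform $\zeta$ through $(1-s\chi)\zeta$. This is an isotopy which preserves good points. It preserves transversality, because
\begin{equation}\label{shrink}
z'+\kappa^2r^2\theta'=(1-\kappa^2)z'+\kappa^2(z'+r^2\theta')>0
\end{equation}
on a transverse arc with $z'>0$, for $0\le\kappa\le1$. Afterwards there is a constant $C>0$ such that $\theta'>-C$ at all points of $A$ off the axis.

Choose $g:P\times S\to[0,C]$, equal to $C$ on $A$ and supported so near $A$ that, for some $\sigma,a>0$, we have $\gamma\in D$ and $z'\ge a$ on
$$A'=\{(p,t+s):(p,t)\in{\rm supp}\,g,\ 0\le s\le\sigma\}.$$
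By Rolle's theorem again, a point of $A'$ is at a definite distance from every other point of its link in $D'$ at the same height. So there is $\ell_0>0$ such that rotating the points of $A'$ about the axis, through any angles in $[0,\ell_0]$, keeps them in $D'$ and creates no double points.

We would like to replace $\zeta$ by $e^{i\ell}\zeta$, where $\ell'=g$. To keep $\ell$ small we must reset it from time to time, and this can be done while a strand runs along the axis.

\smallskip
{\em Step 2: Gates.} Fix $p_0\in P$ and $z_*\in\R$. The link $\gamma_{p_0}$ has finitely many points in $D$ at height $z_*$. Let $T\subset D$ be the union of the horizontal segments which join them to the axis. About these points choose short disjoint arcs of the link, such that $z'$ vanishes at most at the center of each, and $\theta'>0$ on the arc if it does. Choose an open neighborhood $N\subset D'$ of $T$ whose closure meets the link only in the interiors of these arcs.

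The levels slightly {\em above} $z_*$ meet the arcs in $n\ge0$ {\em strands}, each of which is rising ($z'>0$) or falling ($z'<0$). A local maximum contributes no strand, and a local minimum contributes two. Let $(r_j,\theta_j)$ be the limiting position of strand $j$ as the height decreases to $z_*$. Number the strands so that $r_1\le\dots\le r_n$, and so that at a local minimum the rising strand precedes the falling one. Only $r_1$ can be zero. If it is, choose $\mu>0$ less than the other $r_j$, such that $N$ contains the closed disc of radius $\mu$ about the axis at height $z_*$.

Choose $\lambda>0$, called the {\em capacity}, with $(4n+3)\lambda<\pi$ and so small that the following hold. The rotations of $T$ through angles up to $(4n+1)\lambda$ lie in $N$. The sectors
$$\theta_j-\lambda\le\theta\le\theta_j+(4n+2)\lambda\qquad(r_j>0)$$
which belong to different rays are disjoint, and all of them miss some direction $\varphi$. For $p=p_0$ and every height $h>z_*$ sufficiently close to $z_*$ we then have:
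\begin{enumerate}
\item[(a)] If $r_j>0$, strand $j$ is off the axis and its argument differs from $\theta_j$ by less than $\lambda$. If $r_i<r_j$, strand $i$ has smaller radius than strand $j$. If $r_1=0$, the circle $r=\mu$ separates strand $1$ from the others.
\item[(b)] Every point of the link in $\overline N\cup D$ at this height lies on a strand. The segments from the strands to the axis, rotated through angles up to $(4n+1)\lambda$, lie in $N$. So does the disc $r\le\mu$, if $r_1=0$.
\item[(c)] Of two strands which come from one local minimum, the falling one has the smaller argument.
\item[(d)] In the transverse case, if strand $i$ is falling, strand $j$ is rising, $\theta_i=\theta_j$ and $0<r_i<r_j$, then strand $i$ has the smaller argument.
\end{enumerate}
Here (c) holds because $\theta'>0$ on the arc. For (d), (B2) shows that $d\theta/dz$ is smaller on strand $i$ than on strand $j$, and the two arguments agree at height $z_*$. This is why we work above $z_*$.

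Fix one such height. These conditions persist for $p$ in a neighborhood $U$ of $p_0$ and for all heights in a small open interval $J$, of length less than the angle between $\varphi$ and the sectors. We call these data a {\em gate}. In any subinterval $[h-c,h+c]$ of $J$ choose $c>c_1>\dots>c_n>0$. For $j=1,\dots,n$ in turn, perform the following two operations on strand $j$, each with a parameter $s$ running from $0$ to $1$. In the transverse case skip the falling strands.
\begin{enumerate}
\item[(i)] Multiply $\zeta$ by $1-s\beta_j(z)$, where $\beta_j$ is a bump function equal to $1$ near the two heights $h\pm c_j$.
\item[(ii)] Rotate the part $|z-h|<c_j$ through the angle $s\lambda_j$, where $\lambda_j=4(n+1-j)\lambda$.
\end{enumerate}
The supports of the $\beta_j$ are small disjoint neighborhoods of the heights $h\pm c_j$. If $r_1=0$ we treat strand $1$ differently. In (i) we take $\beta_1=1$ near all of $[h-c_1,h+c_1]$. In (ii) we replace $\zeta=0$ on that interval by
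$$s\mu\beta(z)\,e^{i(\varphi\pm(z-h))},$$
where the sign is that of $z'$, and $\beta$ is a bump function supported in $(h-c_1,h+c_1)$ and equal to $1$ at all heights where later strands are altered. After its two operations we say that a strand is {\em parked}. On a rising strand $j$, the point at height $h+c_j$ is its {\em exit}. A parked strand runs along the axis near its exit.

\smallskip
{\em Claim.} Suppose that the points of the rising strands are first rotated through arbitrary angles in $[0,\lambda]$. Then at every stage of the operations the link has no double point at the heights of the gate.

\smallskip
By (b) the strands stay in $N$ and miss the rest of the link. Compare strands $i<j$ at one height. If $r_i=0$, strand $i$ stays in the disc $r\le\mu$. Strand $j$ enters that disc only where it is altered, and there strand $i$ is at radius $\mu$, outside all the sectors.

Now let $r_i>0$. The two strands are never on the axis at the same height, and if $\theta_i\ne\theta_j$ they lie in disjoint sectors. So let $\theta_i=\theta_j$. Suppose that strand $j$ is not altered by the operations at this height. If $r_i<r_j$, it has the larger radius. If $r_i=r_j$, it is the falling strand of a local minimum and has the smaller argument, by (c), since all rotations are forward.

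Suppose finally that strand $j$ is altered here. If strand $i$ is parked, its argument exceeds $\theta_i-\lambda+\lambda_i$, while that of strand $j$ is less than $\theta_i+2\lambda+\lambda_j$, and $\lambda_i-\lambda_j\ge4\lambda$. If strand $i$ is not parked, it was skipped, and (d) applies. This proves the Claim.

\smallskip
A gate is controlled by a {\em weight} $w\in[0,1]$. As $w$ goes from $0$ to $1/2$ we run through all the operations in order. The second half of the interval is used for resetting $\ell$, by the fraction $\tau=\max(0,2w-1)$.

\smallskip
{\em Step 3: Placing the gates.} Put $G=C/a$, and choose $\delta>0$ with $G\delta<\ell_0$ and $\delta<a\sigma$. For each $p_0$ there is a finite chain of gates at heights $h_1<\dots<h_m$, with capacities $\lambda^{(1)},\dots,\lambda^{(m)}$, such that $h_1$ is below $D$, $h_m$ is above $D$, and
\begin{equation}\label{chain}
h_\nu-h_{\nu-1}<\min(\delta,\lambda^{(\nu)}/G)\qquad(2\le\nu\le m).
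\end{equation}
To see this, consider all chains which start below $D$ and satisfy (\ref{chain}). Suppose that the supremum $z_*$ of their last heights is finite. Step 2 gives gates at all heights slightly above $z_*$, {\em all with the same capacity}. One of them extends a chain which ends close enough to $z_*$, a contradiction.

Shrink the intervals $J$ so that (\ref{chain}) holds for all heights in them, the first lies below $D$ and the last lies above $D$. Choose continuous weights $w_1,\dots,w_m:P\to[0,1]$ as follows. The support of $w_1$ lies in a neighborhood of $p_0$ on which all $m$ gates are defined, the support of $w_\nu$ lies in $\{w_{\nu-1}=1\}$, and $w_m=1$ near $p_0$. By compactness there are finitely many chains such that each $p\in P$ has weight $1$ at all the gates of at least one chain. Choose the subintervals $[h-c,h+c]$ of all their gates to be pairwise disjoint.

\smallskip
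{\em Step 4: The rotation.} Define
$$\ell(p,t)=\int_{t-\sigma}^{t}g(p,x)\prod\bigl(1-\tau(p)\bigr)\,dx,$$
where the product runs over the exits which $\gamma_p$ passes between $x$ and $t$. If $g(p,x)\ne0$, the arc $[x,x+\sigma]$ lies in $D$ and rises by more than $\delta$. By (b) and (\ref{chain}) it passes an exit with $\tau=1$ in its interior. Hence the integrand vanishes near $x=t-\sigma$. It follows that $\ell'=g$, except for downward jumps at exits with $\tau>0$. Also $\ell=0$ outside $A'$.

Only the part of the rising arc since the last exit with $\tau=1$ contributes to $\ell$, and it contributes at most $G$ per unit of height. Thus $\ell<\ell_0$ everywhere. If a gate has positive weight, its predecessor in the chain has weight $1$. So, by (\ref{chain}), in that gate $\ell$ is less than the capacity.

The deformation is now performed in two stages. First, with $\ell=0$, increase all the weights from $0$ to their chosen values. Then, keeping the weights fixed, apply the gate operations to $e^{is\ell}\zeta$ instead of $\zeta$, for $0\le s\le1$. The jumps of $\ell$ occur inside intervals on which the new curve runs along the axis. So the curves are smooth and depend continuously on $(p,s)$. They are embedded, by the Claim at the heights of gates of positive weight, and by the choice of $\ell_0$ elsewhere.

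Consider a point which is off the axis after these changes. Either its angular velocity is $\theta'+sg$, or it lies on the special parked arc of strand $1$, where the angular velocity is $|z'|>0$. This proves part 2. In the transverse case only rising arcs are changed. On them we have increased $\theta'$ and decreased $r$, or else made $\theta'$ positive. So part 3 follows from (\ref{shrink}). \endpf

\np{\bf The contributions of Markov.} We use the geometric form of a Markov move. Take a thin cylinder about an arc of $B$ which meets a closed braid in a single arc with $z'\ne0$. The move replaces this by another such arc, with the same ends, which winds once more or once less around $B$. Its sign is the sign of $z'$. The following statement is not used in the proofs of Theorems 1--3, but it explains their relation to the classical theorems.

\begin{proposition}
The path components of $\cB$ (resp.\ $\cB_+$) correspond bijectively to closed braids up to braid isotopy and Markov moves (resp.\ positive Markov moves).
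\end{proposition}

\np{\bf Proof:} Let $\gamma\in\cB$. Cover $\gamma\cap B$ by finitely many disjoint thin cylinders, each of which meets $\gamma$ in one arc with $z'\ne0$ and with ends off $B$. (Use a solid torus for a component which lies in $B$.) Replace each piece by one which misses $B$, has $\theta'>0$, and has the same function $z$ and the same germs at the ends. Call the result a {\em resolution} of $\gamma$.

The replacements with a given winding form a convex set in the coordinates $(r,\theta)$. So the resolution is unique up to braid isotopy and Markov moves, which are positive if $\gamma\in\cB_+$. Its class is unchanged if we pass to smaller cylinders. It is locally constant in $\gamma$, since nearby links have nearby resolutions in the same cylinders.

Conversely, two braided arcs in a cylinder with the same function $z$ and the same germs at the ends are joined by a path of braided arcs. Just multiply both functions $\zeta$ by a cutoff which vanishes except near the ends. This joins $\gamma$ to its resolutions, and it realizes each Markov move. \endpf

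\section{The proofs:}

\np{\bf Proof of Theorem 1.} We begin with the inclusion $\cB_+\cap\cT\subset\cB_+$. For $c\ge0$ the plane field $\xi_c=\ker(\alpha+c\,d\theta)$ is a contact structure on $M$, equal to $\ker(dz+(1+c)r^2d\theta)$ near $B$. Gray's isotopy $\psi_c$, which carries $\xi$ to $\xi_c$, is generated by the field $X\in\xi_c$ with $\iota_Xd\alpha=-d\theta$ on $\xi_c$. Evaluating on $X$ gives $d\theta(X)=0$, as observed in \cite{Pav}. Near $B$, and everywhere in the case of $\R^3$, the isotopy is $r\mapsto r/\sqrt{1+c}$. Hence $\psi_c$ preserves $\cB_+$.

A family in $\cB_+$ has $z'>0$ near $B$, and $\theta'$ has a positive lower bound elsewhere. So it is transverse to $\xi_c$ for some large $c$. A link in $\cB_+\cap\cT$ is transverse to every $\xi_c$. Therefore $\psi_{sc}^{-1}$, $0\le s\le1$, gives the required deformation.

Now let $\gamma$ be a family of transverse links which lies in $\cB_+$ over $\partial P$. Following the plan of \cite{Pav}, we first correct it along the skeleton. In $\R^3$ this step is omitted.

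Say that the family is {\em forward along} a compact set $Y\subset M-B$ if $\theta'>0$ on $\gamma^{-1}(Y)$. It is then forward along a compact neighborhood of $Y$, and it remains so under any deformation which is sufficiently $C^0$-small and decreases $\theta'$ sufficiently little. With $\delta$ as in (G5), put
$$Y_j=\Gamma\cup\{x\in\Sk:f(x)\le\min F+j\delta\}.$$
By (G6) the family is forward along $Y_0=\Gamma$. Suppose it is forward along a compact neighborhood $N$ of $Y_j$. By (G5), the compact set $Y_{j+1}-{\rm int}\,N$ lies in a surface $\Sigma$. Divide it into finitely many compact pieces, each contained in a coordinate patch of $M-B$ in which $\Sigma$ is a coordinate plane.

For one piece $Y$, choose a compact neighborhood $Y'$ in $\Sigma$, inside the patch. Choose a vector field $R$ with compact support in the patch, tangent to $\Sigma$, with $d\theta(R)=1$ on $Y'$. By (E2) we may assume that $Z=\gamma^{-1}(Y')$ has finite fibers. On $Z$ both $\alpha(\gamma')$ and $\alpha(R)$ are positive, by (G6). So we may wrinkle as in (B1), with $C$ greater than the maximum of $-\theta'$ on $Z$.

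This deformation is confined to the support of $R$, and it decreases $\alpha(\gamma')$ and $\theta'$ by an arbitrarily small amount at most. It therefore preserves transversality, the condition over $\partial P$, and forwardness along $N$ and the earlier pieces. The flow of $R$ preserves $\Sigma$, so the new links meet $Y$ only at points of $Z$, where now $\theta'>0$. After all the pieces have been treated, the family is forward along $Y_{j+1}$. After finitely many such steps it is forward along $\Sk$.

Let $A$ be the compact set where $\gamma\in B$ or $\theta'\le0$. It maps into $M-\Sk$, and in the coordinates of (G4) we have $z'>-r^2\theta'\ge0$ on it. Write $A$ as a finite union of compact sets, each of which maps into one of the charts of (G4). Apply Theorem 0 to them in turn. By part 1, each application leaves the hypotheses of the later ones intact. The links stay transverse, and those over $\partial P$ stay good everywhere. At the end all points are good. Since a transverse link has $z'>0$ on $B$, the final family lies in $\cB_+\cap\cT$. \endpf

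For Theorem 2 we need one more tool, an instance of the corrugation method of Nash and Gromov \cite{Gr}. We say that one nonzero vector {\em opposes} another if it is a negative multiple of it.

\begin{lemma}
Let $\gamma$ be a family of links in $\R^3$, let $v_s:P\times S\to\R^3-0$ be a homotopy, and let $E\subset P\times S$ be closed. Assume that $\gamma'$ nowhere opposes $v_0$, and that on $E$ it opposes no $v_s$. Then for some $\eta>0$ there are arbitrarily $C^0$-small isotopies $\gamma^\tau$, stationary near $E$, such that the angle between $(\gamma^\tau)'$ and $-v_{s(\tau)}$ always exceeds $\eta$. Here $s(\tau)$ increases continuously, with pauses, from $0$ to $1$.
\end{lemma}

\np{\bf Proof:} We may assume $|v_s|=1$. Choose $\eta<\pi/8$ so that the angle exceeds $3\eta$ everywhere for $s=0$, and near $E$ for all $s$. Divide $[0,1]$ into intervals on each of which $v_s$ turns by less than $\eta$. If the angle exceeds $2\eta$ at the start of an interval, it exceeds $\eta$ throughout. So it suffices to raise the angle from more than $\eta$ to more than $2\eta$, with $v$ fixed, by an isotopy which is stationary wherever the angle is at least $3\eta$.

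Write $\gamma'=-cv+w$ with $w\perp v$, and let $a$ be the angle. Let $J_0$ be the Bessel function and $j_0$ its first positive zero. Choose a smooth function $b=b(a)$ with values in $[0,j_0)$, which vanishes for $a\ge3\eta$ and satisfies $J_0(b)<\tan\eta/\tan3\eta$ for $a\le5\eta/2$. The loop
$$L(t,x)=J_0(b)^{-1}\bigl(\cos(b\cos x)\,w+\sin(b\cos x)\,v\times w\bigr)$$
is perpendicular to $v$, has length $|w|/J_0(b)$, and has mean $w$ over $0\le x\le2\pi$. For a large integer $N$ the closed curve
$$\gamma(t)+\frac1N\int_0^{Nt}\bigl(L(t,x)-w(t)\bigr)\,dx$$
is within $O(1/N)$ of $\gamma$ and has velocity $-cv+L(t,Nt)+O(1/N)$. Its angle with $-v$ is therefore at least $5\eta/2-O(1/N)$. Replacing $b$ by $sb$, $0\le s\le1$, gives a homotopy during which the angle is at least $a-O(1/N)$.

Near a point $(p_0,t_0)$ with $a\le3\eta$, the inner product with $-v(p_0,t_0)$ increases along all these curves, on a neighborhood independent of $N$. Elsewhere the curve is unchanged. By (E1) the homotopy is an isotopy. \endpf

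\np{\bf Proof of Theorem 2.} Let $\cA$ be the space of admissible links in $\R^3$. Let $\cC$ be the space of pairs $(\gamma,u)$ such that $W_u$ is nowhere zero and $\gamma'$ nowhere opposes it. We regard $\cC$ as a subspace of $\cF$ by taking $v$ linear. Let $\cA'$ be the space of pairs with $\gamma\in\cA$, $uz'\ge0$, and $u\ne0$ on the axis.

We have $\cA'\subset\cC$. Indeed, if $\gamma'$ opposed $W_u$ at some point, then $uz'\geq0$ would give $u=z'=0$ and $r^2\theta'<0$ there, which is not admissible. The map of the theorem factors as
$$\cB\subset\cA\longrightarrow\cA'\subset\cC\subset\cF .$$
The arrow is $\gamma\mapsto(\gamma,z')$. It is a homotopy equivalence, since the conditions on $u$ are convex. We treat the three inclusions.

\smallskip
{\em The inclusion $\cB\subset\cA$.} For an admissible family, the compact set $\{r^2\theta'\le0\}$ is the union of a compact set on which $z'>0$ and one on which $z'<0$. Apply Theorem 0 to the first, and its mirror image under $z\mapsto-z$ to the second. An admissible link which is good everywhere is braided, so this is the required deformation.

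\smallskip
{\em The inclusion $\cA'\subset\cC$.} Take a family in $\cC$ which lies in $\cA'$ over $\partial P$. By (E2), applied to the real part of $\zeta$, we may assume that $Z=\{\zeta=0\}$ has finite fibers. Split $Z$ into compact sets $Z_\pm$ according to the sign of $u$. On $Z_\pm$ the vector $W_u$ is a positive multiple of $\pm\partial_z$.

Wrinkle at $Z_+$ and then at $Z_-$, along $R=\pm\beta(r)\partial_z$, to obtain $uz'>0$ on $Z$. Here $\beta=1$ near $r=0$, and its support is so small that the links over $\partial P$ have $z'\ne0$ there. The sign of $z'$ on those links is then unchanged, so they stay in $\cA'$. The whole family stays in $\cC$, because near each point of $Z_\pm$ some linear function is positive on $\gamma'$, $R$ and $W_u$.

Now $uz'>0$ on a closed neighborhood $N$ of $Z$. Choose a cutoff $\chi$ which equals $1$ near $Z$ and is supported in the interior of $N$, and put $u_s=(1-s+s\chi)u$. Apply Lemma 1 with $v_s=W_{u_s}$ and $E=N\cup(\partial P\times S)$. Take the isotopy so small that the fields $W_{u_s}$ along the moved curves remain nonzero and turn by less than $\eta$. This gives a deformation in $\cC$, which stays in $\cA'$ over $\partial P$. At its end $u$ is supported in $N$, and on $N$ we have $z'\neq0$ and $uz'\ge0$.

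By (E2) we may next assume that $Z'=\{z'=0\}$ has finite fibers. It misses $N$, so $W_u=\partial_\theta$ near it. Wrinkle at $Z'$ along $\partial_\theta$ to obtain $\theta'>0$ there. This changes neither $z$ nor $r$. It keeps the family in $\cC$, and in $\cA'$ over $\partial P$, and the final family lies in $\cA'$.

\smallskip
{\em The inclusion $\cC\subset\cF$.} Let $\cC'$ consist of the formal braids whose path $v$ misses the ray $\R_{\le0}W_u$ at every point. The complement of this ray is star-shaped about $W_u$, so $\cC\subset\cC'$ is a homotopy equivalence.

Given a family $(\gamma,u,v)$ in $\cF$ which lies in $\cC$ over $\partial P$, apply Lemma 1 to $v$, with $E=\partial P\times S$. Let $W^\tau$ be the field $W_u$ along $\gamma^\tau$. Take the isotopy so small that $W^\tau$ is nonzero and makes an angle less than $\eta$ with $v_1$. Equip $(\gamma^\tau,u)$ with the path which runs linearly from $(\gamma^\tau)'$ to $v_{s(\tau)}$, follows $v$ to $v_1$, and runs linearly to $W^\tau$. For $\tau=0$ this is a reparametrization of $v$. It misses the ray $\R_{\le0}W^\tau$ when $\tau=1$, and for all $\tau$ over $\partial P$. So the family has been deformed into $\cC'$, as required. \endpf

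\section{Smooth links and holonomic knots}

Throughout this section $M=\R^3$.

\subsection{A linking number for Markov moves}

Two strands of a link cannot meet the axis at the same height. In a family this forces the loci of positive and negative moves to be disjoint, and so they can be linked.

\medskip
\np{\bf Proof of Theorem 3.} By Theorem 2 we may work in $\cF$. Represent a class in $\pi_2(\cF)$ by a family over $S^2$ for which $\zeta:S^2\times S\to\C$ is smooth and transverse to $0$. Its zero set is a closed oriented 1-manifold, which splits as $Z_+\cup Z_-$ according to the sign of $u$. Since each $\gamma_p$ is injective, the map $(p,t)\mapsto(p,z(p,t))$ sends $Z_+$ and $Z_-$ to disjoint cycles in $S^2\times\R=\R^3-0$. Let $\Lambda$ be their linking number. A generic homotopy gives disjoint cobordisms, so $\Lambda$ is a homotopy invariant. Take the base point off the axis, and use representatives which are constant outside disjoint discs. Then we see that $\Lambda:\pi_2(\cF)\to\Z$ is a homomorphism.

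It remains to find, in any given component, a sphere with $\Lambda\neq0$ which is null-homotopic in $\cL$. Move a formal braid slightly off the axis and deform $u$ to the constant $1$. Any isotopy of the link can then be followed in $\cF$, by carrying $v$ along. So, writing $\zeta=x+iy$, we may assume that the link misses the axis and meets the box $[-2,2]^3$ exactly in the two segments $\{x=\pm1,\ z=0\}$. We may then deform $u$ to $0$.

Let $b:\R\to[0,1]$ be a bump function supported in $(-2,2)$ with $b(0)=1$, and put $m(s)=\sqrt2\sin\pi s$. For $(s_1,s_2,h)$ in the cube $Q=[0,1]^2\times[-1,1]$, replace the two segments by the arcs
$$\begin{array}{lll}
x=1-m(s_1)\,b(y),\quad& z=h\,b(y),\quad& u=b(y)\cos\pi s_1,\\[2pt]
x=-1+m(s_2)\,b(y),& z=0,& u=b(y)\cos\pi s_2 .
\end{array}$$
The $i$-th arc meets the axis only when $s_i=1/4$, where $u>0$, and when $s_i=3/4$, where $u<0$. Thus $\gamma'$ and $W_u$ are nowhere zero over all of $Q$. Since $Q$ is contractible, the path $v$ given at $(0,0,0)$ extends over $Q$.

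The two arcs can meet only if $h=0$ and $m(s_1)+m(s_2)\ge2$, and this does not happen on $\partial Q$. So $\partial Q$ is a 2-sphere in $\cF$. It contracts in $\cL$, by scaling first $m$ and then $h$ to zero.

The zero set of $\zeta$ over $\partial Q$ consists of four circles, $C_i^+=\{s_i=1/4\}$ and $C_i^-=\{s_i=3/4\}$ for $i=1,2$. The circles $C_i^+$ and $C_i^-$ are parallel and unlinked. They are oppositely oriented, since $m'$ has opposite signs at $1/4$ and $3/4$. Each $C_1^\pm$ crosses each $C_2^\pm$ twice, passing over it on the face $h=1$ and under it on the face $h=-1$. Hence $e={\rm lk}(C_1^+,C_2^+)=\pm1$, and
$$\Lambda={\rm lk}(C_1^+,C_2^-)+{\rm lk}(C_2^+,C_1^-)=-2e\ne0 .$$
So this sphere has infinite order in $\pi_2(\cF)\cong\pi_2(\cB)$. \endpf

\np On $\cB_+$ the set $Z_-$ is empty, so this obstruction does not arise in Theorem 1.

\subsection{The formal braid of a holonomic knot}

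A {\em holonomic knot} \cite{Vass,BW} is a function $f:S^1\to\R$ whose 2-jet is an embedding. After a linear change of coordinates we may write the 2-jet as $\gamma=(f'',f',f)$. Put $u=f'''$. Then
$$\gamma'=(f''',f'',f'),\qquad W_u=(-f',f'',f'''),$$
so a quarter turn about the $y$ axis carries $\gamma'$ to $W_u$. This turn supplies a path $v$, and we obtain a continuous map from the space of holonomic knots to $\cF$. It is a bijection on components. Indeed, the components of its source are the knot types, by \cite{Vass,BW}, and so are those of $\cF$, by Theorem 2, Proposition 1 and the theorems of Alexander and Markov.

\medskip
\np{\bf Remark:} Theorems 2 and 3 suggest that in families holonomic knots should be compared with $\cF$ rather than with $\cL$. We have not proved that the map just constructed is a weak equivalence. Theorem 2 provides for families what Markov's theorem provides in \cite{BW}. A corresponding version of their use of Garside's work is still missing.

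\end{document}
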